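\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Rbar}{\overline{\mathcal R}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\RR}{\mathsf R}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\git}{/\!/}

\title{The moduli space of Prym curves of genus $11$ is not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\Rbar_{11}$ of Prym curves has non-negative Kodaira dimension, and that the moduli space of $n$-pointed Prym curves of genus $11$ is of general type for every $n\geq1$. We show that Prym-canonical maps to the spinor tenfold form a family of log canonical Calabi--Yau fourfolds over $\Rbar_{11}$, whose relative canonical class is the canonical class of the base.
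\end{abstract}

\maketitle

\section{Introduction}

Since the work of Harris and Mumford \cite{HM}, a central problem on moduli of curves has been to locate the genus at which a moduli space stops being uniruled. The space $\Mbar_{16}$ is now known to be uniruled \cite{FV3}, while $\Mbar_{19}$ and $\Mbar_{20}$ are of general type \cite{Fa}. For pointed curves of genus $3$ the problem was solved by de Preter \cite{dP}.

We study the same question for the moduli space $\mathcal R_g$ of pairs $(C,\eta)$, where $C$ has genus $g$ and $\eta$ is a line bundle of order $2$. Its compactification $\Rbar_g$ is uniruled for $g\leq9$, see \cite{FV1,FV2} and the references there. It is of general type for $g\geq13$, by Farkas and Ludwig \cite{FL} together with \cite{Br,FJP,Fa}, and $\Rbar_{12}$ has non-negative Kodaira dimension \cite{FL}. This leaves the genera $10$ and $11$. Our main result decides whether $\Rbar_{11}$ is uniruled.

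\begin{theorem}\label{main}
The moduli space $\Rbar_{11}$ has non-negative Kodaira dimension.
\end{theorem}

Let $\mathcal R_{g,n}=\mathcal R_g\times_{\mathcal M_g}\mathcal M_{g,n}$ be the moduli space of $n$-pointed Prym curves.

\begin{corollary}\label{cor}
The space $\Rbar_g$ is not uniruled for any $g\geq11$. The space $\mathcal R_{11,n}$ is of general type for every $n\geq1$.
\end{corollary}

These results fall short of a complete Kodaira classification: we do not compute the exact Kodaira dimension of $\Rbar_{11}$, and genus $10$ stays open.

The usual way to produce pluri-canonical forms on a moduli space of curves is to compute the class of an explicit effective divisor. We obtain them instead from a Calabi--Yau fibration. Let $Y\subset\pp^{15}$ be the spinor tenfold. For a Prym curve $(C,\eta)$, consider the maps $C\to Y$ that pull back $\OO_Y(1)$ to $\omega_C\otimes\eta$, modulo $\Spin_{10}$. A component of the space of such maps gives a normal variety $X$ with a projective morphism
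\[
f:X\longrightarrow R^\circ .
\]
Here $R^\circ\subset\Rbar_{11}$ is a smooth open subset that meets every divisor except those parametrizing reducible stable curves. The first step is to compute the canonical class of $X$.

\begin{proposition}\label{prop:class}
The morphism $f$ is surjective, with general fibre of dimension $4$. For some $m>0$ there is a natural rational section $\Omega$ of $m(K_X-2f^*K_{R^\circ})$. Writing $B=-\frac1m\operatorname{div}(\Omega)$, we have
\[
K_{X/R^\circ}+B\sim_\qq f^*K_{R^\circ}.
\]
\end{proposition}

This formula is useful only if we control $B$ and the singularities of $X$. That is the content of the next two steps.

\begin{proposition}\label{prop:eff}
The divisor $B$ is effective.
\end{proposition}

\begin{proposition}\label{prop:lc}
The pair $(X,B)$ is log canonical over the generic point of $R^\circ$.
\end{proposition}

The canonical bundle formula then gives a pluri-canonical form on $R^\circ$. In Section \ref{sec:end} we use test curves to show that it extends to a resolution of $\Rbar_{11}$.

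\begin{remark}
The construction is modelled on Mukai's description of curves of genus $7$ inside $Y$ \cite{Mu1}, and on his $K3$ Brill--Noether locus in genus $11$ \cite{Mu2}. The closest earlier argument is in \cite{Fa}, where the positivity of the relative canonical class of a rank $2$ Brill--Noether locus is applied to $\Mbar_{20}$. There the fibres are smooth by a Petri theorem. We have no such theorem for maps to $Y$. We replace it by a computation at one point of one degenerate fibre, using the idea behind the residually normal crossing criterion for Frobenius splitting \cite{LMP}. The numerical coincidence in Proposition \ref{prop:class} was suggested by the conformal field theory of pure spinors \cite{Ne,ELS}, which plays no role in the proofs.
\end{remark}

\section{Preliminaries}

\subsection{Divisors on $\Rbar_{11}$}\label{sec:prym}
We follow \cite[Section 1]{FL} and work over $\cc$. Let $\RR$ be the smooth stack of Prym curves of genus $11$. A Prym curve is a quasi-stable curve $C$ with a non-trivial line bundle $\eta$ of total degree $0$. The bundle $\eta$ has degree $1$ on each exceptional component. It comes with an isomorphism, on the union of the other components, between $\eta^{2}$ and the ideal sheaf of the points where the exceptional components are attached. The bundle $L=\omega_C\otimes\eta$ has $h^0(L)=10$ and $h^1(L)=0$.

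Let $\rho$ be the universal curve, and let $\lambda$ and $\delta$ be the pull-backs of the Hodge class and the total boundary class from the stack of stable curves. The forgetful map is simply ramified along the divisor $\Delta_0^{\rm ram}$ of curves with an exceptional component. Hence
\begin{equation}\label{eq:K}
K_\RR=13\lambda-2\delta+\delta_0^{\rm ram}.
\end{equation}
We also have
\begin{equation}\label{eq:push}
\rho_*(\omega^2)=12\lambda-\delta,\qquad \rho_*(\omega\cdot\eta)=0,\qquad \rho_*(\eta^2)=-\tfrac12\delta_0^{\rm ram}.
\end{equation}
In codimension one, the map $\RR\to\Rbar_{11}$ ramifies only along the three divisors of elliptic tails, with index $2$. By \cite[Theorem 6.1]{FL}, pluri-canonical forms on the smooth locus of $\Rbar_{11}$ extend to a resolution of singularities.

We define $R^\circ\subset\Rbar_{11}$ as the open set where the stable model of $C$ has no non-trivial automorphism and is
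\begin{itemize}
\item either smooth of gonality at least $5$,
\item or irreducible with one node, with normalization of gonality $6$.
\end{itemize}
Its complement contains no divisors other than those over $\Delta_1,\dots,\Delta_5\subset\Mbar_{11}$. For a point of $R^\circ$, we write $\tilde C$ for the normalization of the non-exceptional component.

\subsection{The spinor tenfold}\label{sec:spin}
We refer to \cite{Mu1} for the following facts. Let $V$ and $S$ be the vector representation and a half-spin representation of $\Spin_{10}$, of dimensions $10$ and $16$. There is an equivariant symmetric map $Q:S\times S\to V$. The cone of pure spinors
\[
\hat Y=\{s\in S\mid Q(s,s)=0\}
\]
is the cone over the variety $Y=OG(5,10)$, one family of maximal isotropic subspaces of $V$. The tautological subbundle $U$ on $Y$ satisfies $T_Y=\wedge^2U^*$ and $\det U^*=\OO_Y(2)$.

Set $G=\Spin_{10}\times\cc^*$, with Lie algebra $\mathfrak g$ of dimension $46$. It acts transitively on the $11$-dimensional variety $\hat Y\setminus0$.

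The space $S$ has a basis of pure weight vectors $s_I$, indexed by the even subsets $I\subset\{1,\dots,5\}$. The $i$-th coordinate of the weight $w_I$ is $-\frac12$ if $i\in I$, and $\frac12$ otherwise. We have $Q(s_I,s_J)\neq0$ exactly when $|I\triangle J|=4$.

The $40$ roots $\alpha$ correspond to the choice of a pair $\{i,j\}$ and a subset of that pair. The root vector $X_\alpha$ sends $s_I$ to $\pm s_{I\triangle\{i,j\}}$ if $I\cap\{i,j\}$ is the chosen subset, and to $0$ otherwise.

\subsection{Forms without zeros}
Throughout, $m$ is even. A rational $m$-canonical form on a normal variety \emph{has no zeros} if it vanishes along no prime divisor. It may have poles.

\begin{lemma}\label{lem:res}
Let $\Omega$ be a rational $m$-canonical form without zeros on a normal variety $Z$.
\begin{enumerate}
\item Let $Z'$ be a component of the zero set of regular functions $e_1,\dots,e_c$. Suppose that at the general point of $Z'$ the variety $Z$ is smooth, $\Omega$ is regular and the $de_i$ are independent. Then the residue of $\Omega/(e_1\cdots e_c)^m$ has no zeros on the normalization of $Z'$.
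\item Suppose that $Z$ is affine and that $\SL_2$ acts on it preserving $\Omega$. Suppose also that $Z\to Z\git\SL_2$ is a principal bundle outside a subset of codimension at least $2$ in $Z$. Then the induced form on $Z\git\SL_2$ has no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c=1$, part (1) says that the different of an effective divisor is effective \cite[Proposition 4.5]{Ko}. The general case follows by induction on $c$, normalizing at each step.

For (2), every prime divisor of the quotient is dominated by a prime divisor of $Z$. At its general point the quotient map is a principal bundle, so the two orders of vanishing agree.
\end{proof}

The next lemma deduces a global bound on singularities from a local expansion. Compare \cite{LMP} and \cite{HW}.

\begin{lemma}\label{lem:cartier}
Let $X\to R$ be a projective surjective morphism of normal varieties. Let $\Omega$ be a rational $m$-canonical form on $X$ that vanishes along no divisor dominating $R$.

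Suppose there are a variety $X'$ with a dominant generically finite rational map to $X$, functions $x_1,\dots,x_n$ on $X'$, and a component $Z$ of $\{x_1=\dots=x_r=0\}$, such that at the general point of $Z$ the $x_i$ are \'etale coordinates and
\[
\Omega=u\cdot\Big(\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}\Big)^{m},\qquad u \text{ regular},\quad u|_Z=1 .
\]
Then $(X,-\frac1m\operatorname{div}\Omega)$ is log canonical over the generic point of $R$.
\end{lemma}

\begin{proof}
After adjoining an $m$-th root $v$ of $u$ with $v|_Z=1$, we have $\Omega=\theta^m$ for
\[
\theta=v\,d\log x_1\wedge\dots\wedge d\log x_n .
\]
Take a smooth model $X''$ of $X'$, projective over $X$, on which $\operatorname{div}\theta$ has normal crossings. It suffices to show that $\theta$ has at most a simple pole along each divisor of $X''$ dominating $R$.

Spread out all the data and reduce to a perfect field of large characteristic $p\equiv1\pmod m$. Let $\mathrm C$ be the Cartier operator, and put $h=\mathrm C(\theta)/\theta$.

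We first show that $h\neq0$. In the local ring of $Z$, write $v=\sum v_a^p\,x^a$, where $0\leq a_i<p$. Then $h=v_0/v$. Restricting to $Z$ and using the uniqueness of such an expansion gives $v_0|_Z=1$.

Next, at the general point of a divisor of $X$ dominating $R$, write $\Omega=(dz)^m/\varphi$, where $dz$ is a local volume form and $\varphi$ is regular. Since $\theta=(\varphi^{-1/m})^p\,\varphi^{(p-1)/m}dz$, we get
\[
h=\mathrm C\big(\varphi^{(p-1)/m}dz\big)/dz .
\]
So $h$ is a regular function on the generic fibre of $X\to R$, which is normal and projective. Being non-zero, it is a unit there.

Finally, suppose that $\theta$ has a pole of order $k\geq2$ along a divisor dominating $R$. Then $\mathrm C(\theta)$ has a pole of order at most $1+(k-1)/p<k$. This contradicts $\mathrm C(\theta)=h\theta$.
\end{proof}

\section{The volume form on the space of spinor curves}\label{sec:volume}

Let $\mathfrak B$ be the smooth stack of nodal curves $C$ of genus $11$ with a $G$-bundle. Such a bundle is a pair $(\mathcal P,L)$ of a $\Spin_{10}$-bundle and a line bundle. Taking $\mathcal P$ trivial and $L=\omega_C\otimes\eta$ defines a morphism $\RR\to\mathfrak B$. We replace $\mathfrak B$ by an open substack of finite type that contains the image and on which $\omega_C\otimes L$ is ample. It is then a quotient stack.

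Let $\mathfrak A\to\mathfrak B$ parametrize the sections $\gamma$ of $S_{\mathcal P}\otimes L$ with $Q(\gamma,\gamma)=0$. These are Drinfeld's quasi-maps, see \cite{BG}. Let $\mathfrak A^\circ$ be the open substack where $\gamma$ has no zeros. Such a $\gamma$ is a reduction of the $G$-bundle to the stabilizer of a pure spinor. Hence $\mathfrak A^\circ$ is smooth over the stack of curves.

Let $\mathcal T$ be the rank $11$ bundle obtained by pulling back the tangent bundle of $\hat Y\setminus0$ along $\gamma$. The tangent complex of $\mathfrak A^\circ\to\mathfrak B$ is $R\rho_*\mathcal T$, and
\[
\chi(\mathcal T)=8\cdot20-11\cdot10=50 .
\]
Write $d(\mathcal F)=\det R\rho_*\mathcal F$, and define a $\qq$-line bundle on $\mathfrak B$ by
\begin{equation}\label{eq:N}
\mathcal N=2\,d(L^2)-12\,d(L)-\lambda-\tfrac32\big(d(V_{\mathcal P})-10\lambda\big).
\end{equation}

\begin{lemma}\label{lem:grr}
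We have $K_{\mathfrak A^\circ/\mathfrak B}\sim_\qq\mathcal N$ on $\mathfrak A^\circ$, and $\mathcal N\sim_\qq K_\RR$ on $\RR$.
\end{lemma}

\begin{proof}
Grothendieck--Riemann--Roch gives
\[
d(\mathcal F)=\rho_*\big(\mathrm{ch}_2(\mathcal F)-\tfrac12c_1(\mathcal F)\,\omega\big)+\operatorname{rk}(\mathcal F)\,\lambda .
\]
The bundle $\mathcal T$ is an extension of $\wedge^2U^*$ by $\OO$. With $\ell=c_1(L)$, we have $c_1(U^*)=2\ell$ and $\mathrm{ch}_2(U^*)=\frac12\mathrm{ch}_2(V_{\mathcal P})$. Thus $c_1(\mathcal T)=8\ell$ and
\[
\mathrm{ch}_2(\mathcal T)=3\,\mathrm{ch}_2(U^*)+\tfrac12c_1(U^*)^2=\tfrac32\mathrm{ch}_2(V_{\mathcal P})+2\ell^2 .
\]
It follows that $-d(\mathcal T)$ and $\mathcal N$ are both equal to
\[
\rho_*\big(4\ell\omega-2\ell^2-\tfrac32\mathrm{ch}_2(V_{\mathcal P})\big)-11\lambda .
\]
On $\RR$ we have $\ell=\omega+\eta$, and this class becomes $2\rho_*(\omega^2)-2\rho_*(\eta^2)-11\lambda$. By \eqref{eq:K} and \eqref{eq:push}, it equals $K_\RR$.
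\end{proof}

Fix $m$ and isomorphisms realizing the $m$-th multiples of both equivalences. Consider
\[
\mathfrak A\times_{\mathfrak B}\RR=\big\{(C,\eta,\gamma)\ \big|\ \gamma\in H^0(C,\omega_C\otimes\eta)\otimes S,\ Q(\gamma,\gamma)=0\big\}.
\]
We call $\gamma$ \emph{regular} if it has no zeros and $H^1(C,\mathcal T)=0$. At a regular point, this space is smooth over $\RR$ of relative dimension $50$.

On the regular locus, the chosen isomorphisms give a nowhere vanishing relative $m$-canonical form $\hat\Omega$ with values in $-mK_\RR$. This form is $G$-invariant. Indeed, $\Spin_{10}$ has no characters, and the scalars act on $\mathcal N$ with weight
\[
4\chi(L^2)-12\chi(L)=120-120=0 .
\]
Stability of $\gamma$ will always refer to the action of $\Spin_{10}$ on $H^0(C,L)\otimes S$.

\section{A toric fibre}\label{sec:toric}

In this section we construct a stable regular point and prove Proposition \ref{prop:class}. Let $\Gamma$ be the graph whose vertices are the following ten even subsets:
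\[
\begin{array}{ccccc}
\emptyset&12&13&14&2345\\
1234&34&24&23&15
\end{array}
\]
Two vertices are joined if they lie in different rows and in different columns. The graph is $4$-regular, has $20$ edges, and has genus $11$. Adjacent vertices satisfy $|I\triangle J|=2$.

For a root $\alpha$, let $\Gamma_\alpha$ be the subgraph induced on the vertices $I$ with $X_\alpha s_I\neq0$.

\begin{lemma}\label{lem:graph}
Every $\Gamma_\alpha$ is non-empty and connected.
\end{lemma}

\begin{proof}
The graph is preserved by the permutations of $\{2,3,4\}$ and by $I\mapsto I\triangle1234$. Up to these symmetries there are eight cases:
\[
\begin{array}{|c|c|l|l|}\hline
\{i,j\}&I\cap\{i,j\}&\text{vertices of }\Gamma_\alpha&\text{shape}\\ \hline
12&\emptyset&\emptyset,\ 34&\text{edge}\\
12&1&13,\ 14,\ 15&\text{path with centre }15\\
23&\emptyset&\emptyset,\ 14,\ 15&\text{path with centre }15\\
23&2&12,\ 24&\text{edge}\\
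15&\emptyset&\emptyset,\ 23,\ 24,\ 34&\text{star with centre }\emptyset\\
15&5&2345&\text{point}\\
25&\emptyset&\emptyset,\ 13,\ 14,\ 34&\text{star with centre }34\\
25&5&15&\text{point}\\ \hline
\end{array}
\]
In each case the subgraph is a tree.
\end{proof}

Take a rational curve $C_I$ for each vertex of $\Gamma$. For each edge $IJ$, join $C_I$ to $C_J$ by an exceptional component. Let $C_0$ be the resulting quasi-stable curve. It carries a Prym structure $\eta_0$ of degree $-2$ on each $C_I$.

The bundle $L=\omega_{C_0}\otimes\eta_0$ is trivial on each $C_I$ and has degree $1$ on the exceptional components. So $H^0(L)$ has a basis $\{x_I\}$, where $x_I$ vanishes on $C_J$ for $J\neq I$. The torus $\mathbb T=(\cc^*)^{10}$ that rescales the $x_I$ acts by automorphisms of the pair $(C_0,L)$.

Since $Q(s_I,s_J)=0$ for adjacent vertices, the section
\[
\gamma_0=\sum_I x_I\otimes s_I
\]
takes values in $\hat Y\setminus0$.

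\begin{lemma}\label{lem:toric}
The point $\gamma_0$ is regular and stable, and its orbit under $G\times\mathbb T$ is open in the fibre over $(C_0,\eta_0)$. The restriction of $\hat\Omega$ to this orbit is $\mathbb T$-invariant.
\end{lemma}

\begin{proof}
\textbf{Regularity.} A section of $\mathcal T$ is determined by its values on the curves $C_I$, which have the form
\[
\dot s_I=c_I\,s_I+\sum_{\alpha:\ I\in\Gamma_\alpha}c_{I,\alpha}\,X_\alpha s_I .
\]
For each edge $IJ$ they satisfy $Q(\dot s_I,s_J)+Q(s_I,\dot s_J)=0$. If the edge lies in $\Gamma_\alpha$, then
\[
Q(X_\alpha s_I,s_J)=-Q(s_I,X_\alpha s_J)\neq0 .
\]
Different roots contribute to different weight spaces of $V$, so $c_{I,\alpha}=c_{J,\alpha}$. By Lemma \ref{lem:graph}, $c_{I,\alpha}$ depends only on $\alpha$.

Hence $h^0(\mathcal T)\leq10+40=\chi(\mathcal T)$, and $\gamma_0$ is regular. The computation also shows that every tangent vector comes from the action of $G\times\mathbb T$.

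\textbf{Stability.} No root vector kills $\gamma_0$, and the ten weights $w_I$ span $\mathbb R^5$ affinely. So the stabilizer of $\gamma_0$ in $G$ is finite.

Give $H^0(L)$ the Hermitian metric in which the $x_I$ are orthogonal, with $|x_{15}|^2=|x_{2345}|^2=4$ and $|x_I|^2=1$ otherwise. The moment map of $\Spin_{10}$ at $\gamma_0$ is $\sum|x_I|^2w_I=0$. By the Kempf--Ness theorem, the orbit is closed.

\textbf{Invariance.} The first isomorphism of Lemma \ref{lem:grr} is defined on the stack $\mathfrak A^\circ$, so it is $\mathbb T$-equivariant. It remains to compute the character of $\mathbb T$ on $\mathcal N$.

Let $\epsilon$ be the character of $\det H^0(L)$. The space $H^0(L^2)$ has a basis given by the ten squares $x_I^2$ and the twenty products $x_Ix_J$ along the edges. As $\Gamma$ is $4$-regular, $\det H^0(L^2)$ has character $6\epsilon$. The action on $\lambda$ and on $d(V_{\mathcal P})$ is trivial. By \eqref{eq:N}, the character of $\mathcal N$ is $12\epsilon-12\epsilon=0$.
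\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:class}]
Let $\hat X$ be the semistable locus of the irreducible component of $\mathfrak A\times_{\mathfrak B}\RR$ through $\gamma_0$. By Lemma \ref{lem:toric}, it dominates $\RR$, and its general point is regular and stable. The quotient $\hat X\git G$ is projective over $\RR$, with general fibre of dimension $50-46=4$.

We define $X$ as the normalization of its restriction to $R^\circ$. Contracting $\hat\Omega$ with a generator of $\det\mathfrak g$ gives $\Omega$.
\end{proof}

\section{Effectivity of the divisor $B$}

The goal of this section is to prove Proposition \ref{prop:eff}, that is, that $\Omega$ has no zeros. There are three things to control: obstructed points, zeros of $\gamma$, and stabilizers of positive dimension. We start with the stabilizers.

Write $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak h$, with $\mathfrak h\cong\mathfrak{sl}_2$, and consider $\mathfrak{so}_4\oplus\mathfrak{so}_6\subset\mathfrak{so}_{10}$. As representations of $\mathfrak h$,
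\begin{equation}\label{eq:decomp}
S=S_0\oplus(\cc^2\otimes S_1),\qquad \mathfrak g=\mathfrak z\oplus(\cc^2\otimes\mathfrak n)\oplus\mathfrak h .
\end{equation}
Here $\mathfrak z=\mathfrak{sl}_2\oplus\mathfrak{sl}_4\oplus\cc$ has dimension $19$, the space $\mathfrak n$ has dimension $12$, and as representations of $\mathfrak{sl}_2\oplus\mathfrak{sl}_4$ we have $S_0=\cc^2\otimes\cc^4$ and $S_1=(\cc^4)^*$.

The intersection $Y\cap\pp(S_0)$ is the Segre variety $\pp^1\times\pp^3$. At a point $x\otimes y$ of its cone, the tangent space to $\hat Y$ meets $\cc^2\otimes S_1$ in $\cc^2\otimes y^\perp$.

\begin{lemma}\label{lem:stab}
Let $\gamma\in\hat X$ lie over $R^\circ$ and have closed orbit. Let $H$ be the identity component of its stabilizer. If $H$ is not trivial, then up to conjugation $H=\SL_2$ has Lie algebra $\mathfrak h$, and $\gamma$ takes values in $S_0$. In that case the induced map $\tilde C\to\pp^1$ is not constant.
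\end{lemma}

\begin{proof}
The group $H$ is reductive, and it lies in $\Spin_{10}$ by semistability. The centralizer of a maximal torus of $H$ is a proper Levi subgroup. Its Lie algebra is $\bigoplus\mathfrak{gl}_{n_i}\oplus\mathfrak{so}_{2r}$, with $r\neq1$ and $r+\sum n_i=5$.

The curve $\tilde C$ maps to a component of the fixed locus of the torus in $Y$, which has the form $\prod G(k_i,n_i)\times OG(r,2r)$. The centre of $\mathfrak{gl}_{n_i}$ acts on the linear span of this component with weight proportional to $2k_i-n_i$. Semistability forces $n_i=2k_i$ for all $i$.

Hence $r=3$ and there is a single factor $\mathfrak{gl}_2$, so the component is $\pp^1\times\pp^3$. Then $H$ has rank one and its Lie algebra contains $\mathfrak h$, so $H=\SL_2$. If the map to $\pp^1$ were constant, the other factor of $\mathfrak{so}_4$ would destabilize $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eff}]
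Fix a point $(C,\eta,\gamma)\in\hat X$ over $R^\circ$ with closed orbit, and let $H$ be as above. We show that $\Omega$ has no zeros near its image.

\medskip
\textbf{Step 1: we let the bundle vary.} Apply the \'etale slice theorem for stacks \cite[Theorem 1.2]{AHR} to the stack of $G$-bundles on the universal curve over an \'etale chart $R$ of $\RR$. Near our point, we obtain an \'etale chart $[T/G]$, with $T$ smooth and affine. We also obtain an equivariant \'etale map $T\to R\times W$, where
\[
W=\mathfrak g\otimes H^1(C,\OO_C).
\]
We choose this map so that its second component $e:T\to W$ cuts out the bundles $(\text{trivial},\omega\otimes\eta)$.

Let $A'$ be the closure of $\mathfrak A^\circ\times_{\mathfrak B}T$ in $\mathfrak A\times_{\mathfrak B}T$. It is affine, of dimension $\dim T+50=586$. Locally, $\hat X$ is a union of components of $\{e=0\}\subset A'$, and $e$ is a submersion at their general points.

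We claim that the sections with a zero form a subset of codimension at least $2$ in $A'$. Removing the zeros of a section gives a nowhere vanishing section of a twisted bundle, on $C$ or on $\tilde C$. With the bundle allowed to vary in $T$, these form smooth families of the dimension given by Riemann--Roch. The reason is that the adjoint bundle surjects generically onto $\mathcal T$, hence surjects on $H^1$. The dimensions relative to the corresponding stratum of $T$ are as follows.
\begin{itemize}
\item If $C$ is irreducible, with $b\geq1$ zeros, none at a node, the dimension is $50-8b+b\leq43$.
\item If $C$ is irreducible with a zero at the node, it is at most $8\cdot18-99=45$.
\item If $C$ has an exceptional component, then $L$ has degree $19$ on $\tilde C$, and $8\cdot19-99=53$. A zero on $\tilde C$ leaves at most $46$. A zero in the interior of the exceptional component means that its two end points have the same image in $Y$, which leaves $43$.
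\end{itemize}
This proves the claim.

The class $\mathcal N$ comes from $T$, where we may trivialize its $m$-th multiple and $K_T$ equivariantly. By Lemma \ref{lem:grr} and the claim, the normalization of $A'$ then carries an invariant $m$-canonical form without zeros. Its residue along $e=0$ is $\hat\Omega$, up to a unit on $R$.

Let $A\subset A'$ be a Luna slice at $\gamma$. Its normalization inherits an $H$-invariant form without zeros. Let $Z\subset A$ be a component of the preimage of $\hat X$. The quotients $Z\git H$ are quasi-finite over $\hat X\git G$ and together cover a neighbourhood of our point. A zero stays a zero under quasi-finite pull-back. So it is enough to show that the induced form has no zeros on the normalization of $Z\git H$.

If $H$ is trivial, this is Lemma \ref{lem:res}(1). From now on $H=\SL_2$, so that $\dim A=586-43=543$.

\medskip
\textbf{Step 2: we bound the locus where $H$ does not act freely.} According to \eqref{eq:decomp}, write $e=(e_0,e_1,e_2)$. The component $e_0$ is $H$-invariant, $e_1$ takes values in $\cc^2\otimes\cc^{132}$, and $e_2$ takes values in $\mathfrak h\otimes\cc^{11}$.

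The components $e_1$ of $e$ and $\cc^2\otimes S_1$ of the section together define an equivariant map $u:A\to\cc^2\otimes\cc^k$. The maps $u$ and $e_2$, together with the invariant functions, are unramified on $A$ near $\gamma$. So on $\{e_2=0\}$, a point with $u=0$ is fixed by $H$. A point where $u$ has rank one is attracted to a fixed point by a conjugate of the diagonal torus of $H$. We claim that
\begin{equation}\label{eq:dims}
\dim\{e_2=0,\ u=0\}\leq240,\qquad \dim\{e_2=0,\ \operatorname{rk}u=1\}\leq376 .
\end{equation}

A fixed point consists of a bundle in $T^H$ and a section $x\otimes y$ of the cone over $\pp^1\times\pp^3$. Here $\dim T^H=30+19\cdot11=239$. After dividing by the centralizer of $H$, the curve and the bundle contribute $220$ parameters to $A^H$.

Let $b$ be the number of zeros of the section on $\tilde C$, and let $2d$ be the degree of the pull-back of $T_{\pp^1}$. As in Step 1, the section and its zeros contribute a number $\chi_0$ of parameters given by Riemann--Roch.

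The set attracted to a given fixed point has dimension at most that of the weight one part of the tangent space of $A$. This part is contained in the degree zero hypercohomology of the complex $[\mathfrak n_{\mathcal P}\to y^\perp\otimes L]$, placed in degrees $-1$ and $0$. The map is generically surjective onto its target. It is injective on global sections, because the nearby stabilizers have Lie algebra contained in $\mathfrak h$. The dimension is therefore at most $120+\chi_1$, where $\chi_1=\chi(y^\perp\otimes L)$.

Riemann--Roch gives the following bounds. In the last two rows we compute on $\tilde C$ and ignore the gluing conditions.
\[
\begin{array}{|l|c|c|}\hline
&\chi_0&\chi_1\\ \hline
C\text{ irreducible, no zero at a node}&30-2d-3b&10+d+b\\
C\text{ irreducible, zero at the node }(b\geq2)&33-2d-3b&13+d+b\\
C\text{ has an exceptional component}&31-2d-3b&11+d+b\\ \hline
\end{array}
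\]
The degree $d$ can only drop under specialization. So by Lemma \ref{lem:stab} and the definition of $R^\circ$, we have $d\geq5$ near $\gamma$, and $d\geq6$ in the last two rows. In those two rows the curve also has one parameter fewer.

The fixed locus thus has dimension at most $220+20=240$. Adding one parameter for the choice of a Borel subgroup of $H$, the rank one locus has dimension at most $220+120+35+1=376$. This proves \eqref{eq:dims}.

\medskip
\textbf{Step 3: we perturb the non-invariant equations.} Let $M=\operatorname{Hom}(\cc^k,\cc^{132})$ and $N=\dim M$. Let $A_1$ be the component containing $Z\times\{0\}$ of
\[
\big\{(a,\mu)\in A\times M\ \big|\ e_2(a)=0,\ \ e_1(a)+(1\otimes\mu)\,u(a)=0\big\}.
\]
These equations are transverse at the general point of $Z\times\{0\}$. Hence
\[
\dim A_1=543+N-33-264=246+N,
\]
and by Lemma \ref{lem:res}(1) the residue form has no zeros on the normalization $A_1^\nu$.

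At a point where $u$ has rank one, the equations impose $132$ conditions on $\mu$. By \eqref{eq:dims}, the locus $\{\operatorname{rk}u\leq1\}$ has dimension at most $244+N$ in $A_1$. Outside this locus, the quotient by $H$ is a principal bundle. By Lemma \ref{lem:res}(2), the induced form on $A_1^\nu\git H$ has no zeros.

The remaining equations $e_0=0$ and $\mu=0$ are invariant, so they descend to this quotient. They are transverse along the general point of the image of $Z$, because the general point of $Z$ is regular and stable. A last application of Lemma \ref{lem:res}(1) shows that $\Omega$ has no zeros on the normalization of $Z\git H$.
\end{proof}

\section{Pluri-canonical forms on $\Rbar_{11}$}\label{sec:end}

We first use the toric fibre to control the singularities of the general fibre.

\begin{proof}[Proof of Proposition \ref{prop:lc}]
Take an \'etale chart of $\RR$ at $(C_0,\eta_0)$, with coordinates $t_1,\dots,t_{30}$ vanishing at that point. Use $dt_1\wedge\dots\wedge dt_{30}$ to view $\Omega$ as an $m$-canonical form on the total space.

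The maximal torus of $G$ acts on $\gamma_0$ through a $6$-dimensional subtorus of $\mathbb T$. Choose a complementary subtorus $\mathbb T'$, with coordinates $y_1,\dots,y_4$. By Lemma \ref{lem:toric}, the orbit $\mathbb T'\gamma_0$ is transverse to the $G$-orbits in the special fibre.

Near a general point of $\mathbb T'\gamma_0$, choose a subvariety $X'\subset\hat X$ that is smooth over the base and has this orbit as its special fibre. Extend the $y_j$ to functions on $X'$. Then $X'\dashrightarrow X$ is dominant and generically finite.

On the special fibre of $X'$, the relative form is non-zero and $\mathbb T'$-invariant. After scaling $\Omega$ by a constant, we therefore have
\[
\frac{\Omega}{(t_1\cdots t_{30})^m}=u\cdot\Big(\bigwedge_{i=1}^{30}\frac{dt_i}{t_i}\wedge\bigwedge_{j=1}^4\frac{dy_j}{y_j}\Big)^m,\qquad u|_{t=0}=1 .
\]
By Proposition \ref{prop:eff}, this form vanishes along no divisor dominating the base. Lemma \ref{lem:cartier} now applies.
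\end{proof}

We use the canonical bundle formula in the following form. Let $\varphi:X\to R'$ be a morphism of normal projective varieties with connected fibres, and suppose that $K_X+B\sim_\qq\varphi^*D$. Suppose that, over the generic point of $R'$, the divisor $B$ is effective and $(X,B)$ is log canonical. Then
\[
D\sim_\qq K_{R'}+B_{R'}+M_{R'} .
\]
The discriminant $B_{R'}$ is effective over any open set above which $B$ is effective. The moduli part $M_{R'}$ is the push-forward of a semiample $\qq$-divisor from a birational model, by \cite[Theorem 1.5]{BFMT}, which builds on \cite{Am,FG}. In particular, $M_{R'}$ is $\qq$-linearly equivalent to an effective divisor.

\begin{proof}[Proof of Theorem \ref{main}]
Let $X\to R'\xrightarrow{\nu}R^\circ$ be the Stein factorization of $f$. Compactify, and extend $B$ by vertical divisors so that $K_X+B$ stays a pull-back. By Propositions \ref{prop:class}, \ref{prop:eff} and \ref{prop:lc}, the canonical bundle formula applies. Over $R^\circ$ it gives
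\[
\nu^*K_{R^\circ}\sim_\qq K_{R'/R^\circ}+B_{R'}+M_{R'} .
\]
The first term on the right is the ramification divisor of $\nu$, so all three terms are $\qq$-effective. Pushing forward by $\nu$, we obtain a non-zero section $\sigma$ of $kK_{R^\circ}$ for some $k>0$.

View $\sigma$ as a rational section of $kK_\RR$, and write
\[
\operatorname{div}\sigma=D+\sum_\Delta c_\Delta\,\Delta .
\]
The sum runs over the divisors $\Delta$ lying over $\Delta_1,\dots,\Delta_5$, and $D$ is effective and contains none of them. We bound the $c_\Delta$ with the test curves of \cite{FP,FL}.

Let $\Delta$ lie over $\Delta_i$. Attach a fixed general pointed curve of genus $11-i$ at a base point of a general pencil of curves of genus $i$. For $i=1$ we take plane cubics, and then $(\lambda,\delta_0,\delta_1)=(1,12,-1)$. For $2\leq i\leq5$ we take a Lefschetz pencil on a $K3$ surface, and then $(\lambda,\delta_0,\delta_i)=(i+1,\,6i+18,\,-1)$. These curves pass through a general point of $\Delta_i$, and they meet no other $\Delta_j$ with $j\geq1$.

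Let $\Theta\subset\Delta$ be the preimage of such a curve, and let $q$ be its degree over the pencil. If $\eta$ is trivial on the side of genus $i$, then $\Theta\cdot\delta_0^{\rm ram}=0$. Otherwise, a vanishing cycle pairs non-trivially with $2^{2i-1}$ of the $2^{2i}-1$ points of order two, a proportion of at most $\frac23$. As the ramification is simple, in both cases $\Theta\cdot\delta_0^{\rm ram}\leq\frac13\,\Theta\cdot\delta_0$. By \eqref{eq:K},
\[
\tfrac1q\,\Theta\cdot K_\RR\leq
\begin{cases}-5&\text{if }i=1,\\ 3i-15&\text{if }2\leq i\leq5.\end{cases}
\]
No component of $\Theta$ lies in $D$, and $\Theta\cdot\Delta=-q$. Therefore
\[
0\leq\Theta\cdot D=k\,\Theta\cdot K_\RR+q\,c_\Delta .
\]
We conclude that $c_\Delta\geq0$ for every $\Delta$, and that $c_\Delta\geq5k$ for the divisors of elliptic tails.

Vanishing to order $k$ along the elliptic tails is what is needed for $\sigma$ to be regular on the smooth locus of the coarse space $\Rbar_{11}$. By \cite[Theorem 6.1]{FL}, $\sigma$ extends to a resolution of singularities.
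\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first statement combines Theorem \ref{main} with the results for $g\geq12$ recalled in the introduction.

The general fibre of $\mathcal R_{11,n}\to\mathcal R_{11}$ is birational to $C^n$, which is of general type, and the family has variation $30$. For a fibration with fibres $F$ of general type over a base of non-negative Kodaira dimension, the total space has Kodaira dimension at least $\kappa(F)$ plus the variation \cite{Ko2}. Hence $\kappa(\mathcal R_{11,n})\geq n+30=\dim\mathcal R_{11,n}$.
\end{proof}

\end{document}
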